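\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\iip}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Nonlinear heat equation for anharmonic chains]{On the derivation of the nonlinear heat equation for anharmonic chains with velocity flips}
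\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the nonlinear heat equation, with the Green--Kubo conductivity, from the Hamiltonian dynamics of a pinned anharmonic chain whose velocities change sign at random times. This noise transports no energy. The potentials are uniformly convex and asymptotically quadratic, with bounded second derivatives. Neither the anharmonicity nor the distance from equilibrium has to be small, and the noise may be arbitrarily weak. The main step is a hypocoercive Poincar\'e-type inequality that is uniform in the length $N$ of the chain and in its energy. It also gives $L^2$ decay at a rate of order $N^{-2}$ on every energy shell.
\end{abstract}
\maketitle

\section{Introduction}

We study a ring of $N$ oscillators $(q_x,p_x)\in\mathbb R^2$, $x\in\mathbb Z/N\mathbb Z$, evolving by
\begin{equation}\label{eq:model}
\left\{\begin{aligned}
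\mathrm{d}q_x&=p_x\ud t,\\
\mathrm{d}p_x&=-\partial_{q_x}U(q)\ud t-2p_x(t-)\ud\mathcal N_x(t).
\end{aligned}\right.
\end{equation}
Here $U(q)=\sum_x\bigl(W(q_x)+V(q_{x+1}-q_x)\bigr)$, and the $\mathcal N_x$ are independent Poisson processes of rate $\gamma/2>0$. Write $U_x=\partial_{q_x}U$ and let $\sigma_x$ change the sign of $p_x$. The generator is
\[
L=A-\gamma S,\qquad A=\sum_xA_x,\qquad A_x=p_x\partial_{q_x}-U_x\partial_{p_x},\qquad S=\frac12\sum_x(1-\sigma_x).
\]
The energy $H=\sum_xe_x$ is locally conserved: $Le_x=j_{x-1}-j_x$, where
\[
e_x=\tfrac12p_x^2+W(q_x)+V(q_{x+1}-q_x),\qquad j_x=-p_{x+1}V'(q_{x+1}-q_x).
\]

Like the underdamped Langevin dynamics, \eqref{eq:model} combines Hamiltonian transport with a mean friction $-\gamma p$, and the noise acts only on the velocities. For the Langevin dynamics, Cao, Lu and Wang \cite{CLW} used the framework of \cite{AAMN} to obtain a sharp $L^2$ decay rate, which for convex $U$ does not depend on the dimension. There the noise equilibrates the velocities by itself, and what remains is an elliptic problem in the positions. In \eqref{eq:model} the noise leaves every $e_x$ unchanged, so all exchange of energy comes from the Hamiltonian flow.

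The relaxation of such a system is expected to follow Fourier's law. At times of order $N^2$, the temperature at the macroscopic point $y=x/N$ of the torus $\TT=\mathbb R/\mathbb Z$ should solve
\begin{equation}\label{eq:heat}
\partial_t\,\se(T)=\partial_y\bigl(\kappa(T)\,\partial_yT\bigr),
\end{equation}
where $\se(T)$ is the equilibrium energy per site and $\kappa(T)$ is given by the Green--Kubo formula. Deriving \eqref{eq:heat} from mechanics is a basic problem of statistical physics \cite{BLR}. For anharmonic chains it has remained open even with velocity flips \cite{BO,OS,Olla}.

The purpose of this work is to prove \eqref{eq:heat} for the dynamics \eqref{eq:model}, by means of a dimension-free hypocoercive estimate. Sec.~\ref{sec:main} contains the assumptions and results, and Sec.~\ref{sec:review} compares them with earlier work. The proofs are in Sec.~\ref{sec:proofs}.

\subsection*{Notations}
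We write $\Av_x=N^{-1}\sum_x$, $\tau_x$ for the shift, $\nabla g=\tau_1g-g$, and $\ip{\cdot,\cdot}$, $\|\cdot\|$ for the $L^2$ product and norm. Every function has an orthogonal decomposition $g=\sum_\Gamma g_\Gamma$ into \emph{sectors}, where $g_\Gamma$ is odd in $p_x$ for $x\in\Gamma$ and even in the other momenta. Thus $Sg_\Gamma=|\Gamma|g_\Gamma$. We set $\Pi g=g_\emptyset$ and $\|g\|_\pm=\|(1+S)^{\pm1/2}g\|$. The operator $\Theta$ reverses all momenta.

The letters $a,b,c$, when used as indices, run over the $2N$ coordinates, and $|a-b|$ is the distance between their sites. Put
\[
v_a=\partial_aH,\qquad Y_{ab}=v_a\partial_b-v_b\partial_a,\qquad R_x=Y_{p_xp_{x+1}},\qquad V''_x=V''(q_{x+1}-q_x).
\]
Then $A_x=Y_{p_xq_x}$, and for $x\ne x'$
\begin{equation}\label{eq:brackets}
[A_x,A_{x+1}]=V_x''R_x,\qquad [A_x,Y_{p_xp_{x'}}]=Y_{p_{x'}q_x},\qquad [A_{x'},Y_{p_{x'}q_x}]=Y_{q_xq_{x'}}.
\end{equation}
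Let $B$ be an interval of sites or the whole ring. A \emph{shell} of $B$ is obtained by fixing the variables outside $B$ and a non-minimal value of $H$. It carries the microcanonical probability measure. The fields $Y_{ab}$ with $a,b$ in $B$ are antisymmetric for this measure and span the tangent space.

On the infinite lattice, $\mu_T$ is the Gibbs measure at temperature $T$, with mean $\ip{\cdot}_T$, and $\se(T)=\ip{e_0}_T$. Let $\cC$ be the space of smooth functions of finitely many variables whose derivatives grow at most polynomially. Let $\cC_b\subset\cC$ consist of the bounded functions with bounded derivatives. The space $\cH_T$ is the Hilbert completion of $\cC$ for
\[
\iip{f,g}=\sum_x\Cov_{\mu_T}(f,\tau_xg),\qquad \nn{g}^2=\iip{g,g}.
\]
Constants and gradients $\nabla g$ vanish in $\cH_T$. The standard properties of $\mu_T$ that we use are listed in Appendix~\ref{app:gibbs}. Constants $C,c>0$ never depend on $N$.

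\subsection{Assumptions and main results}\label{sec:main}

\begin{assumption}[Convexity]\label{as:convex}
The potentials $V,W$ are smooth with derivatives of polynomial growth, $V$ is even, $V(0)=W(0)=W'(0)=0$, and $0<m\le V'',W''\le M$.
\end{assumption}

\begin{assumption}[Behavior at infinity]\label{as:infty}
As $|r|\to\infty$, the ratios $V'(r)/r$ and $W'(r)/r$ converge to constants $k_V$ and $k_W$.
\end{assumption}

\begin{assumption}[Initial law]\label{as:init}
The relative entropy of the initial law with respect to the Gibbs measure $\propto e^{-H}$ is $O(N)$. The energy profile
\[
\pi^N_t=\Av_x\,e_x(N^2t)\,\delta_{x/N}
\]
converges at $t=0$, weakly in probability, to a deterministic finite measure $\pi_0$ on $\TT$.
\end{assumption}

\begin{remark}
\begin{enumerate}[label=(\roman*),wide]
\item The ratio $M/m$ is arbitrary. Examples include $r^2+1-\cos r$, and any quartic potential $r^2+\lambda r^4$, $\lambda>0$, continued smoothly to quadratic growth outside an arbitrarily large interval.
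\item Assumption~\ref{as:init} holds for local Gibbs measures with any continuous positive temperature profile. Local equilibrium at time zero is not required.
\end{enumerate}
\end{remark}

The conductivity is defined by the Green--Kubo formula in its resolvent form,
\begin{equation}\label{eq:GK}
\kappa(T)=T^{-2}\lim_{\lambda\downarrow0}\iip{j_0,(\lambda-L)^{-1}j_0},\qquad\text{and we put}\quad\Phi(T)=\int_0^T\kappa .
\end{equation}
A \emph{weak solution} of \eqref{eq:heat} is a curve of measures $\pi_t$ with the following properties. For a.e.\ $t$ we have $\pi_t=\se(T(t,y))\ud y$, where $T\in L^2([0,t_0]\times\TT)$ for every $t_0$. For every $t_0$ and smooth $\varphi$,
\begin{equation}\label{eq:weak}
\pi_{t_0}(\varphi_{t_0})-\pi_0(\varphi_0)=\int_0^{t_0}\!\!\int_\TT\bigl(\se(T)\,\partial_t\varphi+\Phi(T)\,\partial_y^2\varphi\bigr)\ud y\ud t .
\end{equation}

\begin{theorem}\label{thm:main}
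Let Assumptions~\ref{as:convex}, \ref{as:infty} and~\ref{as:init} hold, and let $\gamma>0$. The limit \eqref{eq:GK} exists, and $\kappa$ is continuous, bounded and strictly positive on $(0,\infty)$. Equation \eqref{eq:heat} has a unique weak solution $\pi_t$ starting from $\pi_0$. For every $t>0$,
\[
\pi_t^N\longrightarrow\pi_t\qquad\text{weakly, in probability, as }N\to\infty.
\]
\end{theorem}

\begin{remark}
Assumption~\ref{as:infty} is used only for Lemma~\ref{lem:harmonic}, which controls the current at very high energies. The theorem gives no rate of convergence. It does not cover unbounded Hessians, unpinned chains, higher-dimensional lattices, or stationary states between two reservoirs.
\end{remark}

The proof rests on the following inequality. For $\theta\in(0,1)$ let
\[
\Delta=-\sum_{a,b}\theta^{|a-b|}\,Y_{ab}^2\ \ge0 .
\]
The operator $-\Delta$ generates a reversible elliptic diffusion on each shell, and it commutes with the flips.

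\begin{theorem}\label{thm:poincare}
Under Assumption~\ref{as:convex} there are $\theta$, $N_0$ and $C$, depending only on $m,M,\gamma$, with the following property. For $N\ge N_0$, every smooth function $u$ on a shell of the ring and every $\omega\in\mathbb R$,
\begin{equation}\label{eq:hypo}
\Bigl\langle u,\frac{\Delta}{1+\Delta}\,u\Bigr\rangle\le C\bigl(\ip{u,Su}+\|(L-i\omega)u\|^2\bigr).
\end{equation}
Moreover, if $u$ has mean zero on the shell, then $\|e^{tL}u\|\le Ce^{-t/(CN^2)}\|u\|$.
\end{theorem}

We now outline the argument. The energy identity controls only $\ip{u,Su}$, which vanishes on all functions of the $q_x$ and $p_x^2$. Theorem~\ref{thm:poincare} upgrades this to control of a diffusion that does exchange energy. By Plancherel's theorem it is a space-time inequality, as in \cite{AAMN,CLW}, with $\partial_t$ in place of $i\omega$. The missing directions come from the brackets \eqref{eq:brackets}. Two difficulties have to be overcome. Flips do not regularize, so no derivative may be lost. Also, the number of brackets needed to cross a cold stretch of the chain is unbounded. We handle the first by a positive commutator at each frequency of $\Delta$, and the second by a virial estimate in which the random signs produce a square-root cancellation.

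Through a Feynman--Kac bound, \eqref{eq:hypo} then turns quadratic form estimates for $\Delta$ into estimates for \eqref{eq:model} far from equilibrium. It remains to write the current as a gradient, plus a time derivative, plus a remainder that is small for $\Delta$. This needs a statement about closed forms for the elliptic fields $Y_{ab}$ only. No sector condition for $L$ is used.

\subsection{A literature review and comparison}\label{sec:review}
\begin{enumerate}[label=(\roman*),wide]
\item (Hypocoercivity). General methods are developed in \cite{Vil,DMS,AAMN}. For the Langevin dynamics with convex potential, the sharp rate is known in $L^2$ \cite{CLW} and in entropy \cite{Lu1}. These sharp results need a thermostat on every velocity. For chains with thermostats only at the ends, see \cite{Men,Lu2}. Our commutator step is in the spirit of \cite{Vil}, and our use of Bochner's formula follows \cite{CLW}.

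\item (Harmonic chains). With flips, the hydrodynamic limit is known for harmonic potentials \cite{Sim,KOS}. In that case the current is exactly a gradient plus a time derivative. We use this identity at high energies. A heat equation for a harmonic chain under deterministic chaotic forcing is derived in \cite{CLO}.

\item (Anharmonic chains with velocity noise). Stationary states were classified in \cite{FFL}, and weak noise is enough for the Euler scale \cite{OVY}. Bernardin and Olla \cite{BO} proved that the Green--Kubo limit exists for anharmonic chains with flips and gave bounds on it, so we claim no novelty for that part of Theorem~\ref{thm:main}. Liverani and Olla \cite{LO} derived a diffusion for the energies of finitely many oscillators in a weak coupling limit.

\item (Non-gradient methods). The closest result is due to Olla and Sasada \cite{OS}. They use Varadhan's method \cite{Var,KL} to prove that equilibrium energy fluctuations of an anharmonic chain follow the linearized heat equation. To obtain a spectral gap and a sector condition, they take a noise that acts also on the positions, and they assume $m/M>(3/4)^{1/16}$. They leave the nonlinear equation open. Our Lemma~\ref{lem:closed} is a version of Varadhan's theorem on closed forms, and Lemma~\ref{lem:LE} follows the one-block and two-block scheme of \cite{GPV}.
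\end{enumerate}

Table~\ref{tab} summarizes the comparison. To our knowledge, Theorem~\ref{thm:main} is the first derivation of \eqref{eq:heat} for an anharmonic chain in which all energy transport is Hamiltonian.

\begin{table}[ht]\centering
\begin{tabular}{c|c|c|c}\hline
&potentials&noise moves energy&result\\\hline\hline
\cite{Sim,KOS}&harmonic&no&hydrodynamic limit\\
\cite{BO}&anharmonic&no&Green--Kubo limit exists\\
\cite{OS}&close to harmonic&yes&equilibrium fluctuations\\
Theorem~\ref{thm:main}&anharmonic&no&nonlinear heat equation\\\hline
\end{tabular}
\medskip
\caption{Diffusive energy transport in chains with conservative noise.}\label{tab}
\end{table}

\section{Proofs}\label{sec:proofs}

Lemmas~\ref{lem:gap} and~\ref{lem:sum} prepare the proof of Theorem~\ref{thm:poincare}. Lemmas~\ref{lem:FK}--\ref{lem:small} draw its consequences out of equilibrium. Lemmas~\ref{lem:erg}--\ref{lem:high} decompose the current. We prove Theorem~\ref{thm:main} last.

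\subsection{The Poincar\'e-type inequality}

\begin{lemma}\label{lem:gap}
Let $B$ have $k\ge4$ sites. On every shell of $B$,
\[
\operatorname{Var}(w)\le Ck^2\Bigl(\sum_{x\in B}\|A_xw\|^2+\sum_{x,x+1\in B}\|R_xw\|^2\Bigr).
\]
\end{lemma}

\begin{proof}
Given $q$, the momentum is uniform on a sphere. Let $\bar w=\EE[w\,|\,q]$. The spectral gap of Kac's walk \cite{Jan} states that $\|w-\bar w\|^2\le Ck^{-1}\sum_{x<x'}\|w-E_{xx'}w\|^2$, where $E_{xx'}$ averages over rotations of $(p_x,p_{x'})$. Moving $p_{x'}$ next to $p_x$ by quarter turns gives $\|w-E_{xx'}w\|^2\le Ck\sum\|R_\cdot w\|^2$. Hence
\begin{equation}\label{eq:kac}
\|w-\bar w\|^2\le Ck^2\sum\|R_xw\|^2 .
\end{equation}

Put $s=k/2$ and $\vartheta=|p|^2/k=(H-U)/s$. On the shell $\vartheta$ is a function of $q$, and $q$ has density proportional to $\vartheta^{s-1}$. Assume that $w$ has mean zero. By \eqref{eq:brackets} and \cite{Hor}, the operator $-k^{-1}\sum_{x,x'}Y_{p_{x'}q_x}^2$ is hypoelliptic on the compact connected shell. It commutes with rotations of $p$, and on functions of $q$ it acts as
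\[
\mathcal M\phi=-\vartheta\operatorname{tr}D^2\phi+DU\cdot D\phi.
\]
So $\mathcal M\phi=\bar w$ has a smooth solution $\phi(q)$. Put $\beta=D\vartheta\cdot D\phi$. Two integrations by parts give the weighted Bochner identity (compare \cite{Ng})
\[
\EE\bigl[\vartheta^2|D^2\phi|^2\bigr]+\frac{s+1}s\,\EE\bigl[\vartheta\,D\phi\cdot D^2U\,D\phi\bigr]=\EE\bigl[\bar w^2-2\bar w\beta-s\beta^2\bigr]\le2\|\bar w\|^2 .
\]
The second term on the left is at least $m\sum\|A_x\phi\|^2$. The function $\psi=\sum_x(p_x^2-\vartheta)\partial_{q_x}^2\phi$ satisfies $\EE[\psi\,|\,q]=0$ and $\|\psi\|^2\le2\EE[\vartheta^2|D^2\phi|^2]$. Since $\bar w=\psi-\sum A_x^2\phi$,
\[
\|\bar w\|^2=\ip{w-\bar w,\psi}+\sum\ip{A_xw,A_x\phi}\le C\|\bar w\|\Bigl(\|w-\bar w\|^2+\sum\|A_xw\|^2\Bigr)^{1/2}.
\]
Together with \eqref{eq:kac} this proves the lemma.
\end{proof}

\begin{lemma}\label{lem:sum}
Let $Z_x=A_x$ for all $x$, or $Z_x=Y_{p_xq_{x-1}}$ for all $x$. Then $\|\sum_xZ_xw\|\le C_\theta\|\Delta^{1/2}w\|_+$.
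\end{lemma}

\begin{proof}
The field $Z_x$ changes the parity in $p_x$ only. So the $\Gamma$-component of the sum is $\sum_{x\in\Gamma}Z_xw_{\Gamma\setminus x}+\sum_{x\notin\Gamma}Z_xw_{\Gamma\cup x}$. The first part has squared norm at most $|\Gamma|\sum_{x\in\Gamma}\|Z_xw_{\Gamma\setminus x}\|^2$. For $|x-x'|\ge3$ the fields commute, so $\ip{Z_xg_x,Z_{x'}g_{x'}}=\ip{Z_{x'}g_x,Z_xg_{x'}}$. Therefore $\|\sum Z_xg_x\|^2\le C\sum_{x,x'}\|Z_{x'}g_x\|^2$. Apply this to the second part and sum over $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
Let $\theta=e^{-3K}$, with $K=K(m,M)\ge1$ to be chosen. Constants $C$ may depend on $\theta$, while $C_0$ and $C_1$ do not. In this proof $y$ denotes a site. We first show, for real $u$, that
\begin{equation}\label{eq:hypo0}
\ip{u,\Delta(1+\Delta)^{-1}u}\le C\bigl(\ip{u,Su}+\|Au\|_-^2\bigr).
\end{equation}

\emph{Step 1: a fixed frequency.} For $\lambda\ge1$ put $w=(1+\Delta/\lambda)^{-1}u$ and $w_{ab}=Y_{ab}w$. Then $Aw=g_1+g_2$, where
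\[
g_1=(1+\Delta/\lambda)^{-1}Au,\qquad g_2=-(\lambda+\Delta)^{-1}[A,\Delta]w .
\]
Define
\[
\alpha=\|\Delta^{1/2}w\|,\qquad\beta=\|S^{1/2}\Delta^{1/2}w\|+\|(1+\Delta)^{1/2}g_1\|_-+\lambda^{-1/2}\alpha .
\]
We shall prove that $\alpha\le C\beta$.

We have $[A,\partial_a]=\sum_c\mathsf B_{ac}\partial_c$ for a nearest-neighbor matrix $\mathsf B$, which is bounded because the Hessian of $H$ is. Since $AH=0$, also $Av_a=\sum_c\mathsf B_{ac}v_c$. Hence
\[
[A,Y_{ab}]=\sum_c(\mathsf B_{ac}Y_{cb}+\mathsf B_{bc}Y_{ac}).
\]
It follows that $|\ip{g,[A,\Delta]w}|\le C\alpha\|\Delta^{1/2}g\|$ for all $g$, and so
\begin{equation}\label{eq:g2}
\|\Delta^{1/2}g_2\|\le C\alpha,\qquad\|g_2\|\le C\lambda^{-1/2}\alpha\le C\beta .
\end{equation}
Each $Y_{ab}$ permutes the sectors and changes $|\Gamma|$ by at most two. Write $w_{ab}=w^0_{ab}+w^1_{ab}$ with $w^0_{ab}=Y_{ab}\Pi w$. Then $w^0_{ab}$ lies in a single sector, and
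\begin{equation}\label{eq:wab}
\sum\theta^{|a-b|}\|w^1_{ab}\|_+^2\le C\beta^2,\qquad\sum\theta^{|a-b|}\bigl(\|w_{ab}\|_+^2+\|Aw_{ab}\|_-^2\bigr)\le C(\alpha+\beta)^2 .
\end{equation}

\emph{Step 2: the fields $A_x$ and $R_x$.} The functions $A_x\Pi w$ lie in the distinct sectors $\{x\}$. By Lemma~\ref{lem:sum} and \eqref{eq:g2},
\[
\sum\|A_x\Pi w\|^2=2\|A\Pi w\|_-^2\le4\|Aw\|_-^2+4\|A(1-\Pi)w\|^2\le C\beta^2 .
\]
With \eqref{eq:wab} this gives $\sum\|A_xw\|_+^2\le C\beta^2$. Next, $[A_x,A]=V_x''R_x-V''_{x-1}R_{x-1}$, so
\[
\sum\ip{V_x''R_xw,R_xw}=\sum\ip{V''_{x-1}R_{x-1}w,R_xw}+\sum\ip{A_xw,AR_xw}+\sum\ip{A_x(g_1+g_2),R_xw}.
\]
In the first sum on the right, $R_{x-1}\Pi w$ and $R_x\Pi w$ lie in different sectors. By \eqref{eq:wab} that sum is at most $C\beta(\alpha+\beta)$. The same bound holds for the second sum and for the term with $g_1$. The term with $g_2$ equals
\[
\sum\ip{R_xg_2,A_xw}-\Bigl\langle g_2,\sum Y_{p_{x+1}q_x}w\Bigr\rangle ,
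\]
and it obeys this bound too, by \eqref{eq:g2} and Lemma~\ref{lem:sum}. Since $V''\ge m$,
\begin{equation}\label{eq:AR}
\sum_x\bigl(\|A_xw\|^2+\|R_xw\|^2\bigr)\le C\beta(\alpha+\beta).
\end{equation}

\emph{Step 3: the other fields, away from cold stretches.} We use the pointwise relation
\begin{equation}\label{eq:pl}
v_cw_{ab}=v_aw_{cb}+v_bw_{ac}.
\end{equation}
Let $n_x=(p_x^2+U_x^2)^{1/2}$ and $\rho_x^2=\sum_y\theta^{2|x-y|}n_y^2>0$. From now on $x$ is the site of $a$. By antisymmetry,
\begin{equation}\label{eq:half}
\alpha^2\le2\sum_{a,b}\theta^{|a-b|}\int w_{ab}^2\,\one\{|v_b|\le n_x\}.
\end{equation}
We split each integral into three regions.

The first region is $\{n_x\le\eta\rho_x\}$. Squaring \eqref{eq:pl} and summing over $c$ gives
\[
\rho_x^2w_{ab}^2\le2n_x^2\sum_c\theta^{2|a-c|}(w_{cb}^2+w_{ac}^2).
\]
Since $\theta^{|a-b|+|a-c|}\le\theta^{|c-b|}$, this region contributes at most $C_0\eta^2\alpha^2$ to \eqref{eq:half}. Fix $\eta$ so that this is at most $\alpha^2/8$.

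Let $k$ be a large integer, let $N>4k$, and put $\eps=\eta e^{-Kk}/2$. For fixed $x$ define
\[
h=\sum_{|y-x|\le k}h_y,\qquad h_y=\sum_{s\in\{p_y,\,U_{y-1},\,U_{y+1}\}}\log_+\frac{n_y+\eps\rho_x}{|s|+\eps\rho_x}.
\]
The second region is $\{n_x>\eta\rho_x,\ h\le Kk\}$. Multiplying the ratios along the way from $x$ to $y$ gives $|p_y|+\eps\rho_x\ge e^{-h}n_x$. Thus in this region
\[
\tfrac12e^{-Kk}n_x\le|p_y|\le n_y\le\eta^{-1}\theta^{-k}n_x\qquad(|y-x|\le k).
\]
Put $t_y=\partial_{p_y}w/p_y$. Then $\partial_{q_y}w=t_yU_y+A_yw/p_y$ and $t_{y+1}-t_y=R_yw/(p_yp_{y+1})$. So for $|a-b|\le k$,
\[
|w_{ab}|\le C_k\sum_{|y-x|\le k}\bigl(|A_yw|+|R_yw|\bigr).
\]
For $|a-b|>k$, take $c=p_y$ in \eqref{eq:pl}, where $y$ is at distance $k$ from $x$ on a shortest path to $b$. This gives $|w_{ab}|\le2e^{Kk}(|w_{cb}|+|w_{ac}|)$, while $\theta^{|a-b|}=e^{-3Kk}\theta^{|c-b|}$. By \eqref{eq:AR}, the second region contributes at most $C_0e^{-Kk}\alpha^2+C_k\beta(\alpha+\beta)$.

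\emph{Step 4: cold stretches.} The third region is contained in $\{h>Kk\}$. Let $\phi^y_t$ be the flow of $A_y$. We claim that
\begin{equation}\label{eq:hbar}
\bar h_y:=\frac12\int_{-1}^1h_y\circ\phi_t^y\ud t\le C_1(m,M).
\end{equation}
Along this flow $\dot p_y=-U_y$ and $\dot U_y=(\partial_{q_y}^2U)p_y$. So $n_y$ stays comparable to its initial value $n$, and $(p_y,U_y)$ rotates with an angular speed bounded above and below. Hence $p_y$ has boundedly many zeros in $[-1,1]$, and $|p_y|\le\delta n$ only for a time $O(\delta)$. At the other times $U_{y\pm1}$ is piecewise monotone with speed at least $m\delta n$. So $|U_{y\pm1}|\le\delta^2n$ only for a time $O(\delta)$. Removing $\eps\rho_x$ can only increase $h_y$, and \eqref{eq:hbar} follows.

Define
\[
\psi_y=\frac12\int_0^1(1-t)\bigl(h_y\circ\phi^y_{-t}-h_y\circ\phi_t^y\bigr)\ud t,\qquad\psi=\sum_{|y-x|\le k}\psi_y .
\]
Then $|\psi_y|\le C_1$ and $A_y\psi_y=h_y-\bar h_y$. Since $\sigma_y$ reverses the flow, $\psi_y$ lies in the sector $\{y\}$.

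Give tangent vectors the norm $(\sum_{y'}\theta^{2|x-y'|}|\delta z_{y'}|^2)^{1/2}$. In this norm the differential of $\phi_t^y$ is bounded for $|t|\le1$, and that of $h_y$ is at most $C_k/\rho_x$. Every field $\sum_{y'}\pm A_{y'}$ has length $\rho_x$, and $\rho_x\circ\phi^y_t$ is comparable to $\rho_x$. Hence $\sum_{y'}|A_{y'}\psi_y|\le C_k$. We conclude that
\[
h=\sum_y\bar h_y+A\psi-\psi',\qquad\text{where }\psi'=\sum_y\sum_{y'\ne y}A_{y'}\psi_y,\quad\Pi\psi'=0,\quad|\psi'|\le C_k .
\]
The function $(w^0_{ab})^2$ is invariant under flips. So $|\int\psi'w_{ab}^2|\le C_k\|w^1_{ab}\|\,\|w_{ab}\|$. The functions $\psi_yw^0_{ab}$ lie in distinct sectors with $|\Gamma|\le3$. So
\[
\Bigl|\int(A\psi)w_{ab}^2\Bigr|=2|\ip{\psi w_{ab},Aw_{ab}}|\le C\bigl(\sqrt k\,\|w^0_{ab}\|+k\|w^1_{ab}\|_+\bigr)\|Aw_{ab}\|_- .
\]
Now use $\one\{h>Kk\}\le h/(Kk)$ and \eqref{eq:wab}. The third region contributes at most
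\[
(6C_1/K+Ck^{-1/2})\,\alpha^2+C_k\beta(\alpha+\beta).
\]

Choose first $K$ and then $k$ large. The three bounds give $\alpha^2\le\alpha^2/2+C\beta(\alpha+\beta)$, and hence $\alpha\le C\beta$.

\emph{Step 5: conclusion.} For $\lambda$ above some constant $\lambda_0$, the term $\lambda^{-1/2}\alpha$ in $\beta$ can be absorbed. Square the resulting inequality and integrate against $\lambda^{-2}\ud\lambda$ over $[\lambda_0,\infty)$. Since $\int_{\lambda_0}^\infty(\lambda+\Delta)^{-2}\ud\lambda=(\lambda_0+\Delta)^{-1}$, we obtain \eqref{eq:hypo0}. As $Au=Lu+\gamma Su$, this is \eqref{eq:hypo} for $\omega=0$, and it extends to complex $u$.

For general $\omega$ we may assume $\ip{u,Su}\le\|u\|^2/4$, since otherwise \eqref{eq:hypo} is trivial. Then $\ip{\Theta u,u}\ge\|u\|^2/2$. The operator $\Theta L$ is symmetric, so the imaginary part of $\ip{\Theta u,(L-i\omega)u}$ gives $|\omega|\,\|u\|\le2\|(L-i\omega)u\|$. Hence $\|Lu\|\le3\|(L-i\omega)u\|$, which proves \eqref{eq:hypo}.

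If $u$ has mean zero, Lemma~\ref{lem:gap} bounds the left side of \eqref{eq:hypo} below by $cN^{-2}\|u\|^2$. Also $\gamma\ip{u,Su}\le\|u\|\,\|(L-i\omega)u\|$. Therefore $\|(L-i\omega)u\|\ge cN^{-2}\|u\|$ for all $\omega$. Wei's theorem \cite{Wei} states that a contraction semigroup whose generator satisfies $\|(L-i\omega)u\|\ge\Psi\|u\|$ for all real $\omega$ obeys $\|e^{tL}\|\le e^{\pi/2-t\Psi}$. This gives the decay estimate.
\end{proof}

\subsection{Estimates out of equilibrium}

Fix $t_0>0$. Conditioning on an event of probability tending to one, we may assume that $H\le\Lambda N$ and that the initial entropy is at most $\Lambda N$, for a constant $\Lambda$. For a function $X(t,q,p)$, we write $\int_0^{t_0}X$ for $\int_0^{t_0}X(t,q(N^2t),p(N^2t))\ud t$. Put
\[
\cD(w)=\sum_{|a-b|\le2}\|Y_{ab}w\|^2,\qquad Q(w)=N\cD(w)+\|w\|^2 .
\]
Inequalities involving $w$ are meant for all real smooth $w$, on every shell of the ring with $H\le\Lambda N$.

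\begin{lemma}\label{lem:FK}
Let $\delta>0$, and let $(X^i,Z^i)$ be finitely many pairs of bounded functions, which may depend on $N$ and $t$. Suppose that one of the following holds for all $i$:
\begin{enumerate}[label=(\alph*)]
\item $|\int X^iw^2|\le\delta N\ip{w,Sw}+\int Z^iw^2$;
\item $|X^i|\le\delta N$, the $Z^i$ are bounded uniformly in $N$, and
\[
\Bigl|\int X^iw^2\Bigr|+\frac1{\delta N}\int(X^i)^2w^2\le\delta Q(w)+\int Z^iw^2 .
\]
\end{enumerate}
Then $\limsup_N\EE\max_i\bigl(|\int_0^{t_0}X^i|-\int_0^{t_0}Z^i\bigr)\le C\delta$, where $C$ depends only on $m,M,\gamma,\Lambda,t_0$.
\end{lemma}

\begin{proof}
Let $\Xi=c(\pm X^i-Z^i)/(\delta N)$ with $c$ small, and let $t_1=N^2t_0$. By the entropy inequality, it suffices to show that $\EE\exp\int_0^{t_1}\Xi\ud t\le Ce^{4Nt_0}$ for the stationary process on each shell, in microscopic time. This expectation equals $\int u(t_1)$, where $\partial_tu=(L+\Xi)u$, $u(0)=1$, and the time in $\Xi$ is reversed. In case (a) the norm $\|u(t)\|$ does not increase if $c\le\gamma$.

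In case (b), for large $N$ we have $|\Xi|\le2c$ and
\[
\int\Bigl(\Xi+\frac{\Xi^2}{2c}\Bigr)w^2\le c\,\cD(w)+\frac1N\|w\|^2 .
\]
Let $\mathcal K=\Delta(1+\Delta)^{-1}$ and $w=(1+\Delta)^{-1}u$. Then $\ip{w,\Delta w}+\|u-w\|^2=\ip{u,\mathcal Ku}$. For $c\le1/8$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:Xi}
\int(\Xi+\Xi^2)u^2\le\int\Bigl(\Xi+\frac{\Xi^2}{2c}\Bigr)w^2+Cc\|u-w\|^2\le Cc\ip{u,\mathcal Ku}+\frac1N\|u\|^2 .
\end{equation}
Set $\Xi=0$ after time $t_1$, and let $\tilde u=e^{-4t/N}\min(t,1)\,u$. The energy identity gives
\[
\int_0^\infty\Bigl(\frac4N\|\tilde u\|^2+\gamma\ip{\tilde u,S\tilde u}\Bigr)\ud t\le\int_0^\infty\ip{\tilde u,\Xi\tilde u}\ud t+C .
\]
Theorem~\ref{thm:poincare} extends to the domain of $L$. Applied to the Fourier transform of $\tilde u$ in time, it gives
\[
\int_0^\infty\ip{\tilde u,\mathcal K\tilde u}\ud t\le C\int_0^\infty\bigl(\ip{\tilde u,S\tilde u}+\|\Xi\tilde u\|^2+N^{-2}\|\tilde u\|^2\bigr)\ud t+C .
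\]
For small $c$, these two bounds and \eqref{eq:Xi} yield $\int_0^\infty\|\tilde u\|^2\ud t\le CN$. For $t\ge t_1$ we have $\|u(t)\|\ge\int u(t)=\int u(t_1)$. Hence $\int u(t_1)\le Ce^{4t_1/N}$.
\end{proof}

Case (a) will mostly be used through the following bound. If each $g_x$ is odd in $p_x$, then
\begin{equation}\label{eq:odd}
\Bigl|\int\sum_xg_x\,w^2\Bigr|\le\delta N\ip{w,Sw}+\delta^{-1}\int(\Av_xg_x^2)\,w^2 .
\end{equation}

\begin{lemma}[Local equilibrium]\label{lem:LE}
Every subsequence has a further subsequence along which the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\pi^N$ converges in law to $E(t,y)\ud y$, where $E=\se(T)$ is random and $\EE\iint T^2<\infty$. The topology is $L^1$ in time, for a metric of weak convergence in space.
\item Jointly and in the same sense, $\Av_x\tau_xg\,\delta_{x/N}\to\ip{g}_{T(t,y)}\ud y$ for every $g\in\cC$ of at most quadratic growth.
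\item Almost surely, $(1+2T)^{-1/2}\in L^2(0,t_0;H^1(\TT))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By monotonicity of $V'$ and $W'$ we have $m\sum q_x^4\le\sum q_x^3U_x$. Moreover
\[
q_x^3U_x=3q_x^2p_x^2-A_x(q_x^3p_x),\qquad p_x^4=3p_x^2p_{x+1}^2+R_x(p_x^3p_{x+1}),
\]
and $p_x^2(p_{x'}^2-p_{x'+1}^2)=R_{x'}(p_x^2p_{x'}p_{x'+1})$ for $x'\ne x,x-1$. The last identity lets us replace $p_{x+1}^2$ by the average of $p_{x'}^2$ over $x'\neq x$. Since $H\le\Lambda N$, we obtain
\[
\Av e_x^2\le C+\sum_x(A_xg_x+R_xg_x')\qquad\text{with }|g_x|+|g'_x|\le C(e_x+e_{x+1}).
\]
Integration by parts and the Cauchy--Schwarz inequality give $\int(\Av e_x^2)w^2\le CQ(w)$. Also $\Av e_x^2\le\Lambda^2N$. So Lemma~\ref{lem:FK}(b), with a large $\delta$, gives
\begin{equation}\label{eq:mom}
\limsup_N\EE\int_0^{t_0}\Av e_x^2\le C .
\end{equation}
For smooth $\varphi(y)$ we have $\partial_t\pi^N_t(\varphi)=\sum_x\varphi'_N(x/N)j_x$, where $\varphi'_N=N(\varphi(\cdot+1/N)-\varphi)$. The current $j_x$ is odd in $p_{x+1}$. Take any finite family of disjoint time intervals $[s_l,t_l]$, and apply \eqref{eq:odd} and Lemma~\ref{lem:FK}(a) with all choices of signs on these intervals. This gives
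\[
\limsup_N\EE\sum_l|\pi^N_{t_l}(\varphi)-\pi_{s_l}^N(\varphi)|\le C_\varphi.
\]
So $\pi^N_\cdot(\varphi)$ is asymptotically within $C_\varphi s$ in $L^1$ of a step function with mesh $s$. This proves tightness, and \eqref{eq:mom} gives the density.

(ii) Let $g^k_x=k^{-1}\sum_{l=1}^k\tau_{x+l}g$, and let $e^k_x$ be this average for $g=e_0$. Write $\hat g(\se(T))=\ip g_T$. Put $X=\Av_x\min(1,|g^k_x-\hat g(e^k_x)|)$. The fraction of blocks whose energy density or boundary positions exceed a level $n$ is at most $C/n$. On the other blocks we use Lemma~\ref{lem:gap} and the equivalence of ensembles (G3). This gives
\[
\int Xw^2\le o_k(1)\|w\|^2+C_kN^{-1}\cD(w).
\]

Next let $G_0=e^{-p_0^2}$. For $k\le d\le\eps N$ put $D_x=(G_0)^k_x-(G_0)^k_{x+d}$. The exchange of $p_{x+l}$ and $p_{x+d+l}$ reverses the $l$-th summand of $D_x$ and changes $D_x$ by $O(1/k)$. Up to signs of momenta, this exchange is a product $\mathsf s$ of at most $2d$ quarter turns. Hence $\Av_x\|w\circ\mathsf s-w\|^2\le C\eps^2N\cD(w)$, and therefore
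\[
\int(\Av_xD_x^2)\,w^2\le C(k^{-1}+\eps)\,Q(w).
\]
By Lemma~\ref{lem:FK}(b), $\EE\int_0^{t_0}(X+\Av D_x^2)$ tends to zero, uniformly in $d$, as $N\to\infty$, $\eps\to0$ and $k\to\infty$.

The function $\ip{G_0}_T=(1+2T)^{-1/2}$ is strictly monotone. So $e^k_x-e^k_{x+d}$ tends to zero in measure. The bound \eqref{eq:mom} gives uniform integrability. Thus the average of $g$ over $\eps N$ sites is close in $L^1$ to $\hat g$ evaluated at the average energy of these sites. Letting $\eps\to0$ proves (ii).

(iii) The function $\nabla G_0$ has mean zero on each circle in the plane $(p_0,p_1)$. So $\nabla G_0=R_0\phi_0$ for some $\phi_0\in\cC_b$. The sum $X=\sum_x\varphi(t,x/N)\tau_x\nabla G_0$ is bounded uniformly in $N$, and $|\int Xw^2|\le N\cD(w)+C(\Av\varphi^2)\|w\|^2$. Apply Lemma~\ref{lem:FK}(b) to finite families of $\varphi$. By (ii),
\[
\EE\sup_\varphi\iint\bigl((1+2T)^{-1/2}\partial_y\varphi-C\varphi^2\bigr)\le C .\qedhere
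\]
\end{proof}

We fix such a subsequence from now on, and describe the remainders that we can neglect. Let $\cY$ contain one representative, up to sign and translation, of each field $Y_{ab}$ with $|a-b|\le2$. We take $A_0$ and $R_0$ among the representatives. A \emph{flow} is a family $f=(f_Y)_{Y\in\cY}$ of functions, and $\dv f=\sum_YYf_Y$. For a flow $f$ and a function $h$ that is odd in $p_0$, put
\[
\sr_T(h,f)=\|h\|+\|f\|+\nn{\dv f},
\]
with all norms taken at temperature $T$.

The decomposition of the current will depend on the local temperature. Let $\iota_\eps$ be a smooth mollifier supported in $[-\eps,\eps]$. Put $e^\eps_x=(\iota_\eps*\pi^N)(x/N)$ and $E^\eps=\iota_\eps*E$. Let $(a_i)$ be a finite smooth partition of unity on $[0,\infty)$. Let $\varphi(t,y)$ satisfy $|\varphi|\le1$; it may depend on $N$, provided that its $C^1$ norm stays bounded. For a family $g=(g^i)$ of local functions, write
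\[
[g]_x=\varphi(t,x/N)\sum_ia_i(e^\eps_x)\,\tau_xg^i .
\]
The coefficients are invariant under flips. Every local field $Y$ conserves $H$, so
\begin{equation}\label{eq:slow}
|Ye^\eps_x|\le C_\eps N^{-2}\times(\text{energy of the sites near }Y).
\end{equation}

\begin{lemma}\label{lem:small}
Let $h^i\in\cC$ be odd in $p_0$ and of linear growth. Let $f^i$ be flows with components in $\cC_b$. Suppose that $\dv f^i=\Pi A\tilde F^i+\nabla\tilde G^i$, where $\tilde F^i\in\cC_b$ and $\tilde G^i\in\cC$ has linear growth. Then
\[
\limsup_N\EE\Bigl|\int_0^{t_0}\sum_x[h+\dv f]_x\Bigr|\le C\mathcal R^{1/2},\qquad\mathcal R=\EE\iint\sum_ia_i(E^\eps)\,\sr_T(h^i,f^i)^2 ,
\]
where $C$ is as in Lemma~\ref{lem:FK}.
\end{lemma}

\begin{proof}
It suffices to prove the bound $C(\delta+\mathcal R/\delta)$ for every $\delta>0$. For the part with $h$ this follows from \eqref{eq:odd} and Lemmas~\ref{lem:FK}(a) and~\ref{lem:LE}(ii).

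Let $X=\sum_x[\dv f]_x$, and let $Y_x$ be the translate of $Y$. By \eqref{eq:slow}, $X=\sum_{x,Y}Y_x[f_Y]_x+O(1/N)$. Integration by parts gives
\[
\Bigl|\int Xw^2\Bigr|\le\frac\delta2Q(w)+\frac C\delta\int(\Av_x|[f]_x|^2)\,w^2 .
\]
Similarly, with $Z'=-\Av_x\sum_Y[f_Y]_x\,Y_xX$,
\[
\frac1N\int X^2w^2=\int Z'w^2-\frac2N\sum_{x,Y}\int[f_Y]_x\,Xw\,Y_xw+o(1)\|w\|^2 .
\]
Since $f$ is bounded, it follows that $N^{-1}\int X^2w^2\le2\int Z'w^2+o(1)Q(w)$.

Up to $o(1)$, $Z'$ is an average of the local functions $-\sum_Yf^i_Y\,Y\sum_{x'}\tau_{x'}\dv f^{i'}$ with weights $\varphi^2a_ia_{i'}$. These functions have quadratic growth and mean $\iip{\dv f^i,\dv f^{i'}}$. So $Z'$ is bounded uniformly in $N$, and $\limsup\EE\int_0^{t_0}Z'\le\mathcal R$ by Lemma~\ref{lem:LE}(ii) and convexity.

Put $\tilde X=X\one\{|X|\le\delta N\}$. Where $\tilde X\ne X$ we have $|X|\le X^2/(\delta N)$. Hence $\tilde X$ satisfies the hypothesis of Lemma~\ref{lem:FK}(b), and
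\[
\limsup\EE\Bigl|\int_0^{t_0}\tilde X\Bigr|\le C(\delta+\mathcal R/\delta).
\]

It remains to remove the truncation. Constants may now depend on all the data. We have $X/N=\xi+O(1/N)$ with $\xi=\Av[\Pi A\tilde F]_x$. So $|X-\tilde X|\le CN\xi^8$, and we must show that $\EE\int_0^{t_0}\xi^8=o(1/N)$.

We may assume $\Pi\tilde F^i=0$. Let $\eta=\Av[\tilde F]_x$ and $\eta'=\Av[(1-\Pi)L\tilde F]_x$, so that $L\eta=\xi+\eta'+O(1/N)$. The functions $\xi$, $\eta$, $\eta'$ and $A\xi$ are bounded, since $H\le\Lambda N$. As $\xi$ is invariant under flips,
\[
L(\xi^7\eta)=\xi^8+\xi^7\bigl(\eta'+O(1/N)\bigr)+7\xi^6\eta A\xi .
\]
By Dynkin's formula, $\EE\int_0^{t_0}L(\xi^7\eta)=O(N^{-2})$. Young's inequality then gives
\[
\EE\int_0^{t_0}\xi^8\le C\,\EE\int_0^{t_0}(\eta^4+\eta'^4)+CN^{-2}.
\]
Given $q$ and $(|p_x|)$, both $\eta$ and $\eta'$ are centered functions of independent signs. Their squared oscillations in the individual signs sum to $O(1/N)$. So they are sub-Gaussian with variance $O(1/N)$. The logarithmic Sobolev inequality on the discrete cube now gives
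\[
\int N\eta^2\one\{|\eta|>N^{-1/3}\}\,w^2\le C\ip{w,Sw}+Ce^{-cN^{1/3}}\|w\|^2,
\]
and likewise for $\eta'$. Thus Lemma~\ref{lem:FK}(a) applies to $N^{4/3}(\eta^4+\eta'^4)$ with constant $Z$. We conclude that $\EE\int_0^{t_0}\xi^8\le CN^{-4/3}$.
\end{proof}

\subsection{Decomposition of the current}

In the next three lemmas we work on the infinite lattice under $\mu_T$. Constants may depend on $T$, locally uniformly. The first lemma is a linear version of the ergodicity theorem of \cite{FFL}.

\begin{lemma}\label{lem:erg}
The functions $\dv f$, for flows $f$ with components in $\cC$, are dense in the orthogonal complement of $e_0$ in $\cH_T$.
\end{lemma}

\begin{proof}
They are orthogonal to $e_0$. Let $\ell=\iip{\phi,\cdot}$ vanish on them. Then $\ell$ is invariant under rotations of $P=(p_x)_{|x|\le n}$. Fix $F(q)\in\cC$. On centered functions $G(P)$, the functional $G\mapsto\ell(FG)$ has a radial density $\sum_{l\ge1}c_l\,{:}|P|^{2l}{:}$, written in Wick powers. The $c_l$ do not depend on $n$, because Wick powers are martingales in $n$. Also $\|{:}|P|^{2l}{:}\|^2\ge(nT^2)^l$.

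If $F$ is centered, then $\nn{FG}\le C_F\|G\|$ by (G1), so all $c_l$ vanish. If $F=1$, then $\nn G^2\le Cn\|G\|^2$, so only $c_1$ can be nonzero. After subtracting a multiple of $e_0$ from $\phi$, we therefore have $\ell(FG)=0$ for all $F$ and all centered $G$.

Now $0=\ell(A_x(p_xF))=\ell(T\partial_{q_x}F-U_xF)$. So the density of $\ell$ on functions of $(q_x)_{|x|\le n}$ depends only on $q_{\pm n}$. Thus $\ell(F)=\ell(\EE[F\,|\,q_{\pm n}])$, which tends to zero by (G1). Hence $\ell=0$.
\end{proof}

Let $\cZ$ be the space of flows with components in $\cC_b$ such that $\dv f=\nabla G$ for some $G\in\cC$ of linear growth. We identify a function $\sv$ with the flow whose only component is $f_{A_0}=\sv$. We call $\sv\in L^2(\mu_T)$ \emph{solenoidal} if $\sum_x\ip{\tau_x\sv,A_xg}=0$ for all $g\in\cC$.

\begin{lemma}\label{lem:closed}
Every solenoidal $\sv$ lies in the $L^2(\mu_T)$-closure of $\cZ$.
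\end{lemma}

\begin{proof}
Let $\xi$ be an $L^2$ flow orthogonal to $\cZ$. Extend it by translation to a family $\xi_{ab}$, $|a-b|\le2$. We must show that $\ip{\sv,\xi_{A_0}}=0$.

\emph{Step 1: a potential.} Let $B=[-4n,4n]$. Let $\mathcal F$ be generated by the variables in $B$ and the two adjacent positions. Take smooth compactly supported functions $g_{ab}$ of these variables, for $a,b$ in $B$ with $|a-b|\le2$. If $\sum Y_{ab}g_{ab}=0$, then translating each $g_{ab}$ produces an element of $\cZ$, so $\sum\ip{\xi_{ab},g_{ab}}=0$.

For general $g$ we may assume that $g$ vanishes near the null set where $H$ is minimal in $B$. We solve the hypoelliptic equation $\sum Y_{ab}^2\phi=\sum Y_{ab}g_{ab}$ shell by shell, and apply the previous remark to $g_{ab}-Y_{ab}\phi$. Lemma~\ref{lem:gap} gives
\[
\Bigl|\sum\ip{\xi_{ab},g_{ab}}\Bigr|\le Cn^{3/2}\Bigl\|\sum Y_{ab}g_{ab}\Bigr\|.
\]
By duality there is $u=u_n\in L^2(\mathcal F)$, with mean zero on the shells of $B$, such that
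\[
Y_{ab}u=\EE[\xi_{ab}\,|\,\mathcal F]\quad\text{weakly},\qquad\|u\|\le Cn^{3/2}.
\]
Below, identities for smooth functions are applied to weakly differentiable ones by cutoff and mollification. This is allowed by Friedrichs' lemma, since the fields have Lipschitz coefficients.

\emph{Step 2: the potential has no slope.} Let $g\in L^2$ be local. Let $I$ be an interval with $|I|\ge n$ such that the $\tau_xg$, $x\in I$, are $\mathcal F$-measurable. We claim that
\begin{equation}\label{eq:slope}
\sum_{x\in I}\ip{u,\tau_xg}=o(n^2).
\end{equation}
The sum is at most $Cn^2(\nn g+o(1))$, and it is $o(n^2)$ when $g=\dv f$. The flow with $f_{R_0}=\phi_0$, from the proof of Lemma~\ref{lem:LE}(iii), belongs to $\cZ$. So $c_n=\ip{u,\tau_xG_0}$ does not depend on $x\in B$. Since $\iip{G_0,e_0}\ne0$, Lemma~\ref{lem:erg} shows that the sum in \eqref{eq:slope} equals
\[
|I|\,c_n\,\iip{g,e_0}/\iip{G_0,e_0}+o(n^2).
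\]
For $g=e_0$ and $I=B$ the sum is $O(n^{3/2})$, because $u$ has mean zero on shells. Hence $c_n=o(n)$, which proves \eqref{eq:slope}.

\emph{Step 3: boundary derivatives.} For $-2n\le l<-n$ and $n<r\le2n$, put $u^{l,r}=\EE[u\,|\,q_{[l,r]},p_{(l,r)}]$ and $u'_l=u^{l-3,r}-u^{l+1,r}$. We claim that
\begin{equation}\label{eq:bdry}
\|\partial_{q_l}u^{l,r}\|\le C(1+\|u_l'\|).
\end{equation}
Let $P=(p_{l-2},p_{l-1},p_l)$ and $\mathbf Y=P\partial_{q_l}-U_l\partial_P$. The components of $\mathbf Yu'_l$ are conditional expectations of components of $\xi$. So $\|\mathbf Yu_l'\|\le C$. We have $\mathbf Y\cdot(PU_l/|P|^2)=\partial_{q_l}^2U-U_l^2/|P|^2$. Integrating this against $(u_l')^2$ gives the Hardy inequality
\[
\bigl\|U_lu'_l/|P|\bigr\|\le C(1+\|u_l'\|).
\]
Let $\EE_P$ integrate out $P$. Gaussian integration by parts gives
\[
\partial_{q_l}\EE_Pu'_l=\EE_P\Bigl[\frac{P\cdot\mathbf Yu'_l}{|P|^2}+\Bigl(\frac{|P|}T-\frac1{|P|}\Bigr)\frac{U_lu'_l}{|P|}\Bigr].
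\]
Since $\EE|P|^{-2}<\infty$, this has norm at most $C(1+\|u_l'\|)$. Integrating out also the positions to the left of $l$ produces $u^{l,r}-u^{l+1,r}$. It adds to the derivative a conditional covariance with $V'(q_l-q_{l-1})/T$, whose conditional variance is bounded by (G1). As $u^{l+1,r}$ does not depend on $q_l$, \eqref{eq:bdry} follows.

\emph{Step 4: conclusion.} For $l<x<r$, $A_xu^{l,r}$ is the conditional expectation of $\tau_x\xi_{A_0}$. Test the solenoidal condition with $u^{l,r}$. Martingale convergence gives
\[
(r-l)\ip{\sv,\xi_{A_0}}+o(n)=-\ip{\tau_l\sv,p_l\partial_{q_l}u^{l,r}}-\ip{\tau_r\sv,p_r\partial_{q_r}u^{l,r}} .
\]
Average over $l$ and $r$. Orthogonality of martingale differences gives $\sum_l\|u'_l\|^2\le4\|u\|^2$. So by \eqref{eq:bdry} the average of the first term on the right is at most $Cn\|\sv\|$, and this bound holds for any function in place of $\sv$.

To show that this average is $o(n)$, we may therefore replace $\sv$ by an element of $\cC_b$. After an integration by parts the term becomes $\ip{u,\tau_lg}$. By the Markov property, $g$ is a local $L^2$ function that does not depend on $l$, $r$ or $n$. Now \eqref{eq:slope} applies. The second term is symmetric. Hence $\ip{\sv,\xi_{A_0}}=0$.
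\end{proof}

Suppose that $r,F\in\cC$ and $\Pi r=\Pi AF$. Note that $\Pi AF=\sum_xA_xF_{\{x\}}$. Translating each component gives
\begin{equation}\label{eq:red}
r+\nabla G=h(r)+A_0\sv(F),\qquad h(r)=\sum_{\Gamma\ne\emptyset}\tau_{-\min\Gamma}\,r_\Gamma,\qquad\sv(F)=\sum_x\tau_{-x}F_{\{x\}},
\end{equation}
for some $G\in\cC$. The function $h(r)$ is odd in $p_0$. Orthogonality of the sectors gives $\|h(r)\|\le\nn r$ and $\|\sv(F)\|^2\le\iip{F,SF}$.

\begin{lemma}\label{lem:kappa}
\begin{enumerate}[label=(\roman*),wide]
\item For every $\delta>0$ there is $\chi\in\cC$ such that $\nn{j_0+L\chi}<\delta$ and $\sv(\chi)$ is within $\delta$ of a solenoidal function.
\item The limit \eqref{eq:GK} exists, and $\kappa$ is continuous, bounded and positive. If $j_0+LF+\nabla G=h+\dv f$, with all functions in $\cC$ and $h$ odd in $p_0$, then
\[
|\kappa(T)-\partial_T\ip G_T|\le C\,\sr_T(h,f).
\]
\end{enumerate}
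\end{lemma}

\begin{proof}
(i) The operator $L$ on $\cC$ is dissipative in $\cH_T$. For $g\in\cC$, let $g_n(t)\in\cC$ be its evolution when the sites outside $[-n,n]$ are frozen. This dynamics preserves $\mu_T$. Since the Hessian is bounded, Gronwall's lemma shows that
\[
(L-\partial_t)g_n=\sum_{|x|=n+1}p_x\partial_{q_x}g_n
\]
has $L^2$ norm at most $Ce^{Ct-n}$. By (G1), $(\lambda-L)\int_0^{\sqrt n}e^{-\lambda t}g_n\ud t\to g$ in $\cH_T$. So the closure of $L$ generates a contraction semigroup, namely that of the infinite dynamics, and $\cC$ is a core.

Put $\chi_\lambda=(\lambda-L)^{-1}j_0$. Since $Sj_0=j_0$,
\begin{equation}\label{eq:chi}
\lambda\nn{\chi_\lambda}^2+\gamma\iip{\chi_\lambda,S\chi_\lambda}=\iip{j_0,\chi_\lambda}\le\nn{j_0}^2/\gamma .
\end{equation}
Hence there are $\chi^n\in\cC$ with $j_0+L\chi^n\to0$ in $\cH_T$ and $\sv(\chi^n)$ bounded in $L^2$. In $\cH_T$ we have $A_0\sv(\chi^n)=\Pi(j_0+L\chi^n)$. So every weak limit of $\sv(\chi^n)$ is solenoidal. Suitable convex combinations converge strongly, which proves (i).

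(ii) Take the covariance of the given identity with the formal sum $\sum_xxe_x$, which $A$ maps to $\sum_xj_x$. This gives
\[
T^2\partial_T\ip G_T=\iip{j_0,F}+O(\|f\|).
\]
Next pair the identity with $\Theta\chi_\lambda$ in $\cH_T$. Since $\Theta L$ is symmetric and $\lambda\chi_\lambda\to0$,
\[
\iip{j_0,F}=\iip{j_0,\chi_\lambda}+\iip{\Theta\chi_\lambda,h+\dv f}+o(1)\qquad(\lambda\to0).
\]
The term with $h$ is $O(\|h\|)$ by \eqref{eq:chi}.

For $g\in\cC$, apply Theorem~\ref{thm:poincare} to $u=\sum_x\tau_xg$ on the ring, and integrate over the shells with the Gibbs weight. Split $\Theta u$ into $w=(1+\Delta)^{-1}\Theta u$ and $\Theta u-w$, and integrate by parts in the term with $w$. Letting $N\to\infty$ gives
\[
|\iip{\Theta g,\dv f}|\le C\bigl(\|f\|+\nn{\dv f}\bigr)\bigl(\iip{g,Sg}^{1/2}+\nn{Lg}\bigr).
\]
This extends to $g=\chi_\lambda$. Altogether,
\[
\limsup_{\lambda\to0}\bigl|\iip{j_0,\chi_\lambda}-T^2\partial_T\ip G_T\bigr|\le C\,\sr_T(h,f).
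\]
By (i), \eqref{eq:red} and Lemma~\ref{lem:closed}, there are identities for which $\sr_T$ is arbitrarily small at a given temperature. By (G2) it is then small at nearby temperatures too. So $\kappa$ exists, is continuous, and obeys the stated bound. It is bounded by \eqref{eq:chi}, since $\nn{j_0}^2\le CT^2$ uniformly in $T$.

For positivity let $F^0=(A_1-A_0)(p_0p_1/V''_0)$. By \eqref{eq:brackets},
\begin{equation}\label{eq:F0}
\Pi AF^0=p_0^2-p_1^2 .
\end{equation}
The covariance with $\sum xe_x$ gives $\iip{j_0,F^0}=T^2$. Also $\Pi L^*F^0=0$ in $\cH_T$. Therefore
\[
T^2=\iip{\chi_\lambda,(\lambda-L^*)F^0}\le C\iip{\chi_\lambda,S\chi_\lambda}^{1/2}+o(1),
\]
and \eqref{eq:chi} gives $\kappa(T)>0$.
\end{proof}

The current grows quadratically, while Lemma~\ref{lem:small} allows only linear growth. Also, \eqref{eq:mom} does not make $j_x^2$ uniformly integrable. The next two lemmas deal with this. For an integer $\ell\ge3$ let $B=[-\ell-1,\ell+1]$. Let $\varsigma$ be the sum of all terms of $H$ that involve a site of $B$, plus the squares of the two adjacent positions. Then $\varsigma$ is constant on the shells of $B$. It is comparable, uniformly in $\ell$, to the squared norm of its variables.

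\begin{lemma}\label{lem:harmonic}
There are $F_\infty,G_\infty\in\cC$ of quadratic growth, with $\ip{G_\infty}_T=c_\infty T$ and $c_\infty$ independent of $\ell$, such that $r_\infty=j_0+LF_\infty+\nabla G_\infty$ depends only on the variables of $\varsigma$ and has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $|r_\infty|\le C_\ell\,\varsigma$ everywhere, and $|r_\infty|\le Ce^{-c\ell}\varsigma$ where $\varsigma\ge K_\ell$, for some $K_\ell$.
\item $\Pi r_\infty$ is a sum of terms $A_xg$ and $R_xg$, with fields acting inside $B$ and quadratic forms $g$.
\item $\Pi r_\infty=\Pi AF^\sharp$ for some $F^\sharp\in\cC$ in the same variables, and $\sv(F^\sharp-F_\infty)$ is solenoidal.
\end{enumerate}
\end{lemma}

This is a computation for the harmonic chain, given in Appendix~\ref{app:harm}. Let $\zeta_K=\zeta(\varsigma/K)$, where $\zeta$ is smooth, takes values in $[0,1]$, vanishes on $[0,1]$ and equals one on $[2,\infty)$.

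\begin{lemma}\label{lem:high}
For $K\ge K_\ell$ and $|\varphi|\le1$, the sum $X=\sum_x\varphi(t,x/N)\tau_x(\zeta_Kr_\infty)$ satisfies $\limsup_N\EE|\int_0^{t_0}X|\le Ce^{-c\ell}$.
\end{lemma}

\begin{proof}
Let $r_x$ be the $x$-th term. Let $\delta$ stand for quantities of the form $C\ell^Ce^{-c\ell}$. By Lemma~\ref{lem:harmonic}(ii), $r_x$ has mean zero on each shell of $B+x$. On such a shell, with $\bar w$ the mean of $w$,
\[
\Bigl|\int r_xw^2\Bigr|=\Bigl|\int r_x(w^2-\bar w^2)\Bigr|\le Ce^{-c\ell}(\tau_x\varsigma)\,\|w\|\,\|w-\bar w\| .
\]
We apply Lemma~\ref{lem:gap}, sum over $x$, and use the bound $\int(\Av e_x^2)w^2\le CQ(w)$ from the proof of Lemma~\ref{lem:LE}. This gives $|\int\sum_xb_xr_xw^2|\le\delta Q(w)$ whenever $|b_x|\le1$ and $b_x$ is constant on the shells of $B+x$. We also have $\sum|r_x|\le\delta N$.

Take first $b_x=1$. Then take $b_x=(\delta N)^{-1}\sum_{|x'-x|>2\ell+4}r_{x'}$, and note that the remaining terms of $X^2$ sum to at most $\delta^2\sum e_x^2$. This verifies the hypothesis of Lemma~\ref{lem:FK}(b) with $Z=0$.
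\end{proof}

\subsection{The hydrodynamic limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The statements on $\kappa$ are in Lemma~\ref{lem:kappa}. Let $T_1,T_2$ be weak solutions with the same initial measure, and put $g(t)=\int_0^t(\Phi(T_1)-\Phi(T_2))$. Then $\partial_y^2g=\se(T_1)-\se(T_2)\in L^2$, and
\[
\iint\bigl(\se(T_1)-\se(T_2)\bigr)\bigl(\Phi(T_1)-\Phi(T_2)\bigr)=-\tfrac12\|\partial_yg(t_0)\|^2\le0 .
\]
Both $\se$ and $\Phi$ are strictly increasing, so $T_1=T_2$.

Refine the subsequence of Lemma~\ref{lem:LE} so that $\pi^N_{t_0}$ converges jointly to a random measure $\pi_{t_0}$. It suffices to show that \eqref{eq:weak} holds almost surely for each smooth test function, which we now call $\psi$. We may assume $|\partial_y\psi|\le1$. With $\varphi=N(\psi(t,\cdot+1/N)-\psi)$,
\begin{equation}\label{eq:cons}
\pi^N_{t_0}(\psi_{t_0})-\pi_0^N(\psi_0)-\int_0^{t_0}\pi_t^N(\partial_t\psi)\ud t=\int_0^{t_0}\sum_x\varphi(t,x/N)\,j_x .
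\end{equation}
Fix $\ell$, an interval $I=[1/n,n]$ of temperatures, and $\delta>0$. Put $j^K=(1-\zeta_K)r_\infty$ and $F^\sharp_K=(1-\zeta_K)F^\sharp$. These functions have compact support. Since $A_x\zeta_K=0$ for $x\in B$, we have $\Pi j^K=\Pi AF^\sharp_K$.

\emph{Step 1: temperatures in $I$.} At a given $T_*\in I$, take $\chi$ from Lemma~\ref{lem:kappa}(i). The function
\[
r=r_\infty+L(\chi-F_\infty)=j_0+L\chi+\nabla G_\infty
\]
satisfies $\nn r<\delta$ and $\Pi r=\Pi A\tilde F$, where $\tilde F=F^\sharp+\chi-F_\infty$. By Lemmas~\ref{lem:closed} and~\ref{lem:harmonic}(iii), $\sv(\tilde F)$ is within $2\delta$ of some $f_*\in\cZ$. With $h=h(r)$ and $f=\sv(\tilde F)-f_*$, \eqref{eq:red} becomes
\[
r+\nabla G=h+\dv f,\qquad\sr_{T_*}(h,f)<4\delta .
\]
The same bound holds for $T$ near $T_*$. For such $T$, Lemma~\ref{lem:kappa}(ii) gives $|c_\infty+\partial_T\ip G_T-\kappa(T)|\le C_n\delta$. Cover $I$ by finitely many of these neighborhoods $I_i$, $i\ge1$.

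Now replace $\chi-F_\infty$ by a compactly supported approximation $F^i$ in the same variables. Replace $(r_\infty,F^\sharp)$ by $(j^K,F_K^\sharp)$, with $K\ge K_\ell$ large. This changes $h$, $f$, $\dv f$ and $G$ arbitrarily little in $L^2(\mu_T)$, uniformly on $I$. We obtain
\begin{equation}\label{eq:dec}
j^K+LF^i+\nabla G^i=h^i+\dv f^i .
\end{equation}
Here $G^i$ has linear growth, $(h^i,f^i)$ satisfies the hypotheses of Lemma~\ref{lem:small}, and
\begin{equation}\label{eq:good}
\sr_T(h^i,f^i)\le5\delta,\qquad|c_\infty+\partial_T\ip{G^i}_T-\kappa(T)|\le C_n\delta\qquad(T\in I_i\cap I).
\end{equation}

\emph{Step 2: other temperatures.} Multiply the quadratic forms of Lemma~\ref{lem:harmonic}(ii) by $1-\zeta_K$ and translate them. This gives \eqref{eq:dec} for an additional index $i=0$, with no term $LF^i$. The hypotheses of Lemma~\ref{lem:small} hold again. For all $T$ and $K$ we have $\ip{G^0}_T=0$ and, by (G1) and (G2), $\sr_T(h^0,f^0)\le C_\ell T$.

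Choose the partition of unity so that $a_i$ is supported in $\se(I_i\cap I)$ for $i\ge1$, and $a_0$ vanishes on $\se([2/n,n/2])$. The integrand on the right of \eqref{eq:cons} equals
\begin{equation}\label{eq:four}
\sum_x\varphi\,\tau_x(\zeta_Kr_\infty)+\sum_x[h+\dv f]_x-\sum_x[L(F_\infty+F)]_x-\sum_x[\nabla(G_\infty+G)]_x .
\end{equation}
We let $N\to\infty$ and then $\eps\to0$. By Lemmas~\ref{lem:high} and~\ref{lem:small}, the first two terms contribute, in $L^1$, at most
\begin{equation}\label{eq:err}
Ce^{-c\ell}+C\delta+C_\ell\Bigl(\EE\iint T^2\,\one\{T\notin[2/n,n/2]\}\Bigr)^{1/2}.
\end{equation}

\emph{Step 3: the time derivative.} By Dynkin's formula, $\int_0^{t_0}L\sum_x[F_\infty+F]_x$ equals $O(1/N)$ plus a martingale. By \eqref{eq:mom} the martingale has variance $O(1/N)$. The third term of \eqref{eq:four} differs from $L\sum_x[F_\infty+F]_x$ by the terms in which $A$ acts on $e^\eps_x$. These are bounded by $C\max_x|NAe_x^\eps|$. Now $NAe^\eps_x$ is an average of the currents against a smooth kernel, and $\ip{j_0}_T=0$. By Lemma~\ref{lem:LE}(ii), these terms vanish as $N\to\infty$.

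\emph{Step 4: the gradient.} By summation by parts and Lemma~\ref{lem:LE}(ii), the time integral of the last term of \eqref{eq:four}, with its sign, converges to
\[
\iint c_\infty T\,\partial_y^2\psi+\sum_{i\ge1}\iint\partial_y\bigl(a_i(E^\eps)\,\partial_y\psi\bigr)\,\ip{G^i}_T .
\]
Write $\ip{G^i}_T=g_1(T)+g_2(T)$, where $g_1$ is $C^1$ with compact support in $(0,\infty)$ and $g_2$ vanishes near $I$. By Lemma~\ref{lem:LE}(iii), $g_1(T)\in L^2(0,t_0;H^1)$. So in the part with $g_1$ we can integrate by parts and let $\eps\to0$.

The part with $g_2$ is supported on the set $\Omega_\eps$ where $E^\eps\in\se(I)$ and $g_2(T)\ne0$. At each point of $\Omega_\eps$, the function $(1+2T)^{-1/2}$ varies by a fixed amount within distance $\eps$. So $|\Omega_\eps|=O(\eps^2)$ almost surely. Let $\bar E$ be the mean of $E$ over $[y-\eps,y+\eps]$. A smooth nonnegative kernel satisfies $|\iota'|\le C\sqrt\iota$, and hence $|\partial_yE^\eps|\le C\eps^{-1}(E^\eps\bar E)^{1/2}$. Also $|g_2|\le C(1+E)^{1/2}$, because $G^i$ has linear growth. By H\"older's inequality, the part with $g_2$ is at most
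\[
C\eps^{-1}|\Omega_\eps|^{1/2}\,\|1+E\|_{L^2}^{1/2}\,\|1+E\|_{L^2(\Omega_\eps)}^{1/2}\longrightarrow0 .
\]
The gradient term therefore tends almost surely to $\iint\tilde\Phi(T)\,\partial_y^2\psi$, where
\[
\tilde\Phi(0)=0,\qquad\tilde\Phi'(T)=c_\infty+\sum_{i\ge1}a_i(\se(T))\,\partial_T\ip{G^i}_T .
\]
By \eqref{eq:good} and the boundedness of $\kappa$,
\[
|\tilde\Phi(T)-\Phi(T)|\le C_n\delta T+C/n+CT\one\{T>n/2\}.
\]

By Fatou's lemma, the expected absolute difference between the two sides of \eqref{eq:weak} is at most \eqref{eq:err} plus $C\,\EE\iint|\tilde\Phi(T)-\Phi(T)|$. Let $\delta\to0$, then $n\to\infty$, then $\ell\to\infty$. Since $\EE\iint T^2<\infty$, the bound tends to zero. So every subsequential limit is the unique weak solution. This limit is deterministic, and hence the convergence holds in probability.
\end{proof}

\appendix
\section{The harmonic identity at high energy}\label{app:harm}

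\begin{proof}[Proof of Lemma~\ref{lem:harmonic}]
Write $d_x=q_{x+1}-q_x$, and let $o(\varsigma)$ refer to $\varsigma\to\infty$ at fixed $\ell$. Put
\[
\tilde\jmath=-\tfrac12k_V(p_0+p_1)d_0,\qquad F_\infty=\tfrac12V(d_0)+\tilde\jmath/\gamma .
\]
By Assumption~\ref{as:infty}, $j_0+\frac12LV(d_0)=-\frac12(p_0+p_1)V'(d_0)=\tilde\jmath+o(\varsigma)$. Since $S\tilde\jmath=\tilde\jmath$,
\[
j_0+LF_\infty=\gamma^{-1}A\tilde\jmath+o(\varsigma),\qquad A\tilde\jmath=\tfrac12k_V\bigl(p_0^2-p_1^2+(U_0+U_1)d_0\bigr).
\]
Here $U_x=k_Wq_x+k_V(d_{x-1}-d_x)+o(\varsigma^{1/2})$. Therefore
\[
j_0+LF_\infty+\nabla G=o(\varsigma),\qquad G=\frac{k_V}{2\gamma}\bigl(p_0^2-k_Wq_0^2+k_Vd_{-1}d_0\bigr).
\]
Let $\mathsf g$ be the Green function of the linear map $q\mapsto k_Wq_x+k_V(d_{x-1}-d_x)$ on $\mathbb Z$. It decays exponentially, because $k_W\ge m$. Define $G_\infty$ by replacing each monomial $q_xq_{x'}$ of $G$ with $\sum_{|s|\le\ell}\mathsf g(x'-s)\,q_xU_s$. Then $|\nabla(G_\infty-G)|\le Ce^{-c\ell}\varsigma+o(\varsigma)$, which proves (i).

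We have $q_xU_s=\delta_{xs}p_x^2-A_s(q_xp_s)$. So $G_\infty$ is a combination of squared momenta, with coefficients independent of $\ell$, and of terms $A_s(q_xp_s)=\Pi A(q_xp_s)$. This gives $\ip{G_\infty}_T=c_\infty T$.

Finally, $\Pi r_\infty=\Pi AF_\infty+\nabla G_\infty$, and $\Pi AF_\infty=\gamma^{-1}\sum_xA_x\tilde\jmath_{\{x\}}$. Property (ii) follows from $p_x^2-p_{x+1}^2=R_x(p_xp_{x+1})$. The function $F^\sharp$ is obtained by using \eqref{eq:F0} instead. Since $\Pi A(F^\sharp-F_\infty)=\nabla G_\infty$ vanishes in $\cH_T$, the function $\sv(F^\sharp-F_\infty)$ is solenoidal.
\end{proof}

\section{Properties of the Gibbs measures}\label{app:gibbs}

Under $\mu_T$ the momenta are independent $N(0,T)$ variables. The positions form an independent, stationary and reversible Markov chain. We set $\mu_0=\delta_0$. The following facts are standard consequences of Assumption~\ref{as:convex}.

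\begin{enumerate}[label=(G\arabic*),wide]
\item All finite-dimensional conditional laws of the positions are $(m/T)$-uniformly log-concave. The transition operator contracts Lipschitz constants by the factor $M/(M+m)$, and by reversibility it contracts centered $L^2$ functions by the same factor. So if $g$ depends on $n$ consecutive sites, then $\sum_x|\Cov(g,\tau_xg)|\le Cn\|g\|^2$, uniformly in $T$. For $F\in\cC$, $\EE[F\,|\,q_{\pm n}]$ converges to $\ip F_T$ exponentially fast in $L^2$.

\item For $f,g\in\cC$, the quantities $\ip g_T$ and $\iip{f,g}$ are continuous in $T$ and are the limits of their analogues on the ring. We have $T^2\partial_T\ip g_T=\iip{g,e_0}$. In particular $\se'\ge1/2$. Also $\ip{e_0^2}_T\le CT^2$.

\item (Equivalence of ensembles.) Let $g\in\cC$ have at most quadratic growth. Consider shells of a block of $k$ sites whose energy density and boundary positions are bounded. Then $g^k-\hat g(e^k)\to0$ in probability as $k\to\infty$, uniformly over these shells. Here we omit the boundedly many terms that depend on variables outside the block.

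Indeed, the law of $q$ on the shell has density proportional to $(H-U)_+^{k/2-1}$. Choose the temperature $T$ at which the canonical mean of $H-U$ is $(k/2-1)T$. The canonical variance of $U$ is $O(kT^2)$. So the shell law has a bounded density with respect to the canonical one, and it inherits the law of large numbers. Given $q$, the momenta are uniform on a sphere. Small energy densities are covered by the continuity of $g$ at the origin.
\end{enumerate}

\end{document}
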